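\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\En{\mathcal E}
\def\be{\mathbf e}
\def\Hom{\operatorname{Hom}}
\def\tr{\operatorname{tr}}

\title{The distribution of ranks of random symmetric matrices modulo exponentially large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the rank modulo $p$ of an $n\times n$ random symmetric integer matrix and of the Laplacian of a random graph. We prove that it follows the same law as for a uniform symmetric matrix over $\F_p$, with an exponentially small error, for every odd prime $p\le e^{cn}$ modulo which the entries are not too concentrated. This range is best possible apart from the value of $c$. The range previously known for sign matrices was $p\le \exp(cn^{1/4})$. We deduce a Gaussian law for the number of primes up to $e^{cn}$ dividing the determinant, or dividing the number of spanning trees of a random graph.
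\end{abstract}

\keywords{Random symmetric matrices, rank distribution, spanning trees, Erd\H{o}s--Kac theorem}
\subjclass[2020]{Primary 60B20, 15B52, Secondary 05C80, 11N60}

\maketitle

\section{Introduction}
Many arithmetic properties of a large random integer matrix do not depend on the law of its entries. The simplest of these is the rank modulo a prime. For symmetric matrices, the expected answer can be described as follows.

Let $p$ be an odd prime. For an $n\times n$ matrix $A$ over $\Z$ or $\F_p$, let $K_p(A)$ be the dimension of its kernel over $\F_p$. If $A$ is uniform among the symmetric matrices over $\F_p$, then a classical enumeration (see \cite{Mac}, \cite{FG}) shows that $\P(K_p(A)=k)$ tends to
$$\pi_p(k):=\frac{\prod_{i\ge 0}(1-p^{-2i-1})}{\prod_{i=1}^{k}(p^i-1)}$$
as $n\to\infty$. Suppose instead that $A$ is a \emph{symmetric sign matrix}, that is, its entries on and above the diagonal are independent and uniform in $\{-1,1\}$. Its rank has been studied in three settings:
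\begin{enumerate}
\item[(A)] (Fixed characteristic) The prime $p$ is fixed and $n\to\infty$.
\item[(B)] (Characteristic zero) The rank is taken over $\Q$.
\item[(C)] (Growing characteristic) The prime $p$ grows with $n$.
\end{enumerate}

In setting (A), the law $\pi_p$ is universal. This was shown by Maples \cite{Map2}, and Wood \cite{Wood} determined the limiting law of the whole Sylow $p$-subgroup of the cokernel. Quantitative results for a fixed modulus have recently been obtained by Shen \cite{Shen}.

In setting (B), Costello, Tao and Vu \cite{CTV} proved in 2006 that $A$ is invertible with probability tending to $1$. After a series of improvements, including the bound $\exp(-c\sqrt n)$ of Campos, Mattos, Morris and Morrison \cite{CMMM}, it was shown by Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} that
\begin{equation}\label{cjms}
\P(\det A=0)\le e^{-cn}.
\end{equation}
Recent preprints give bounds of the form $e^{-ckn}$ for corank $k$ \cite{LYY} and the sharp exponential rate in (\ref{cjms}) \cite{OAI}.

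Setting (C) asks for an asymptotic formula for an event of probability about $1/p$, and so combines the difficulties of (A) and (B). Maples \cite{Map2} treated $p=o(n^{1/8})$. In 2021, Ferber, Jain, Sah and Sawhney \cite{FJSS} proved that, for some $\eta>0$,
\begin{equation}\label{fjss}
\P(K_p(A)=k)=\pi_p(k)+O\left(\exp(-\eta n/\log p)\right)\qquad\text{for } 2<p\le \exp(\eta n^{1/4}).
\end{equation}
To our knowledge this is the widest range in the literature. For matrices with $n^2$ independent entries, exponentially large primes are accessible (\cite{Map1}, \cite{NP}, \cite{NW1}), but the proofs rely on the independence of the rows.

In this article, we reach exponentially large primes in the symmetric case. Let $\xi$ be an integer-valued random variable and let $0<\alpha<1$. We call a prime $p$ \emph{admissible} if it is odd and
$$\P(\xi\equiv a \bmod p)\le 1-\alpha\qquad\text{for all } a\in\Z.$$
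Let $\xi_{ij}$, $0\le i<j\le n$, be independent copies of $\xi$. Let $A_0$ be any symmetric integer matrix, either deterministic or independent of the $\xi_{ij}$, and let $\be_1,\dots,\be_n$ be the standard basis vectors. We consider
\begin{equation}\label{wigner}
A=A_0+\sum_{1\le i<j\le n}\xi_{ij}\,(\be_i\be_j^\top+\be_j\be_i^\top).
\end{equation}
This includes symmetric sign matrices, adjacency matrices of random graphs, and their shifts.

\begin{thm}\label{main}
There are constants $c,C>0$, depending only on $\alpha$, such that the following holds. If $A$ is given by $(\ref{wigner})$ and $p\le e^{cn}$ is an admissible prime, then
$$\sum_{k\ge 0}\big|\P(K_p(A)=k)-\pi_p(k)\big|\le Ce^{-2cn}.$$
In particular,
\begin{equation}\label{divis}
\P(p\mid \det A)=\frac1p\left(1+O(p^{-2}+e^{-cn})\right).
\end{equation}
\end{thm}

The first two rows of a symmetric sign matrix agree with probability $2^{-n}$. Thus (\ref{divis}) fails when $p/2^n\to\infty$, and the range in Theorem \ref{main} is optimal apart from the value of $c$. Taking $p$ near the top of the range gives another proof of (\ref{cjms}).

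\subsection{Laplacians of random graphs}
Our method also applies when the diagonal is determined by the other entries. We put $\be_0=0$ and consider
\begin{equation}\label{laplace}
A=A_0+\sum_{0\le i<j\le n}\xi_{ij}\,(\be_i-\be_j)(\be_i-\be_j)^\top.
\end{equation}
If $A_0=0$ and $\xi\in\{0,1\}$, then $A$ is the reduced Laplacian of an Erd\H{o}s--R\'enyi graph on $n+1$ vertices. Its cokernel is the sandpile group and its determinant is the number of spanning trees. Wood \cite{Wood} treated fixed primes in this model. Nguyen and Wood \cite{NW2} treated growing primes, with savings of the form $\exp(-n^{c})$ for a small constant $c$.

\begin{thm}\label{main-laplace}
Theorem \ref{main} also holds for the matrices $(\ref{laplace})$.
\end{thm}

The range is again optimal apart from $c$, since a vertex of $G(n+1,1/2)$ is isolated with probability $2^{-n}$.

\subsection{Characteristic polynomials}
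Following Breuillard and Varj\'u \cite{BV} and Eberhard \cite{Eb}, the authors of \cite{FJSS} used (\ref{fjss}) to study the characteristic polynomial of a symmetric sign matrix. Under the Riemann hypothesis for Dedekind zeta functions, they showed that it is reducible with probability $O(\exp(-cn^{1/4}))$. We obtain an exponential bound.

\begin{thm}\label{irred}
Assume the Riemann hypothesis for the Dedekind zeta functions of all number fields. Let $A$ be an $n\times n$ symmetric sign matrix or the adjacency matrix of $G(n,1/2)$. Then the characteristic polynomial of $A$ is irreducible over $\Q$ with probability $1-O(e^{-c'n})$, where $c'>0$ is absolute.
\end{thm}

All the other results of this article are unconditional.

\subsection{Probabilistic interpretation}
Equation (\ref{divis}) says that a large prime divides $\det A$ about as often as it divides a random integer. We shall also see that these events are nearly independent for any fixed number of primes. This leads to a theorem of Erd\H{o}s--Kac type. For an integer $D$, let
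$$\omega(D,x):=\#\{p\le x:\ p\mid D\}.$$

\begin{thm}\label{clt}
Fix a non-constant integer-valued random variable $\xi$, and let $A$ be given by $(\ref{wigner})$ or $(\ref{laplace})$. There is $c>0$ such that, for all real numbers $a<b$,
$$\lim_{n\to\infty}\P\left(a<\frac{\omega(\det A,e^{cn})-\log n}{\sqrt{\log n}}<b\right)=\frac{1}{\sqrt{2\pi}}\int_a^b e^{-t^2/2}\,dt.$$
\end{thm}

For sign matrices and for spanning trees we have $|\det A|\le n^{O(n)}$, so a nonzero determinant has $O(\log n)$ prime factors above $e^{cn}$. Hence, with probability tending to $1$, the total number of distinct prime factors lies between $(1-o(1))\log n$ and $C\log n$. We do not prove a Gaussian law for the total number, since our method gives no information about the primes above $e^{cn}$.

\subsection{Remarks on proofs}
We place the indicator function of the event $K_p(A)=k$ between two polynomials in $p^{K_p(A)}$. This reduces the problem to the moments $\E\, p^{rK_p(A)}$, which Wood \cite{Wood} studied by Fourier analysis for fixed $p$ and $r$. We need them whenever $p^r\le e^{cn}$. The Fourier transform of $p^{rK_p}$ is supported on matrices of rank at most $2r$, so the task is to count symmetric matrices of small rank with small entries.

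If we retain only the conditions on one off-diagonal block, the count becomes a moment of the corank of a matrix with \emph{independent} entries. The device of retaining an off-diagonal block also occurs in \cite{CJMS}. We bound the resulting moment by adapting to $\F_p$ the argument of Hunter, Kwan, Sauermann and Sawhney \cite{HKSS}, which builds on Kahn, Koml\'os and Szemer\'edi \cite{KKS}, Tao and Vu \cite{TV1} and the level set method of Hal\'asz \cite{Hal}. This bound is too large only by a small exponential factor. To save that factor, we look at the set of values available to one column. If this set is large, it expands under addition. If it is small, a random sample of the columns nearly determines it, as in the container argument of \cite{CMMM}.

\subsection{Outline}
Section \ref{prelim} contains notation and the Fourier expansion of $p^{rK_p}$. Section \ref{polys} constructs the majorants and minorants. Section \ref{sumsets} proves a sumset inequality, and Section \ref{iid} applies it to matrices with independent entries. In Section \ref{strategy}, we reduce Theorems \ref{main} and \ref{main-laplace} to a counting estimate, which is proved in Section \ref{counting}. Theorems \ref{irred} and \ref{clt} are proved in Section \ref{apps}.

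\section{Preliminaries}\label{prelim}
We write $e(t)=e^{2\pi i t}$ and $h(\gamma)=-\gamma\log\gamma-(1-\gamma)\log(1-\gamma)$. For $\gamma\le 1/2$, a set of size $s$ has at most $e^{h(\gamma)s}$ subsets of size at most $\gamma s$.

Throughout, $m>1$ is a product of distinct admissible primes and $R=\Z/m\Z$. Let $\eta=\xi-\xi'$, where $\xi'$ is an independent copy of $\xi$. For $x\in R$, we define $\|x\|\in[0,1]$ by
$$\|x\|^2:=1-|\E\, e(\xi x/m)|^2=\tfrac12\,\E\,|1-e(\eta x/m)|^2.$$
For a vector $u$ over $R$, we put $\|u\|^2=\sum_i\|u_i\|^2$. We note that
\begin{equation}\label{char}
|\E\, e(\xi x/m)|\le e^{-\|x\|^2/2}.
\end{equation}

\begin{lem}\label{length}
We have $\|u\pm v\|\le\|u\|+\|v\|$. Every nonzero subgroup of $R$ contains an element $x$ with $\|x\|^2\ge\alpha$. Every nonzero $x\in R$ satisfies $\|x\|^2\ge \alpha/m^2$.
\end{lem}
\begin{proof}
The first assertion follows from Minkowski's inequality, since $|1-zw|\le|1-z|+|1-w|$ when $|z|=|w|=1$. The mean of $\|x\|^2$ over the subgroup of order $d>1$ is $1-\P(d\mid\eta)\ge\alpha$. For the last assertion, apply the first two to the subgroup generated by $x$.
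\end{proof}

For $0<\mu\le 1/2$, let $\eta_\mu$ be a copy of $\eta$ with probability $\mu$, and $0$ otherwise. Then
\begin{equation}\label{lazy}
e^{-2\mu\|x\|^2}\le \E\, e(\eta_\mu x/m)=1-\mu\|x\|^2\le e^{-\mu\|x\|^2}.
\end{equation}
Modulo an admissible prime $p$, the variable $\eta_\mu$ takes each value with probability at most $1-\mu\alpha$. On a subspace $V\subseteq\F_p^N$ of codimension $k$, some $k$ coordinates are determined by the others. Hence a vector $X$ whose coordinates are independent copies of $\eta_\mu$ satisfies Odlyzko's bound
\begin{equation}\label{odlyzko}
\P(X\in V)\le e^{-\mu\alpha k}.
\end{equation}

We shall use Kneser's theorem \cite[Theorem 5.5]{TV2}: if $X,Y$ are finite nonempty subsets of an abelian group and $H=\{g: g+X+Y=X+Y\}$, then $|X+Y|\ge|X|+|Y|-|H|$.

For symmetric matrices $A,Z$ over $R$, we put $\langle A,Z\rangle=\frac12\tr(AZ)$. We also put
$$M_p(r):=\prod_{i=0}^{r-1}(1+p^i).$$

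\begin{prop}\label{fourier}
Let $p$ be an odd prime and $0\le r\le n$. For symmetric $n\times n$ matrices $A$ over $\F_p$,
$$p^{rK_p(A)}=\sum_{Z}c_{p,r}(Z)\,e(\langle A,Z\rangle/p),$$
where $Z$ runs over the symmetric matrices of rank at most $2r$. If $Z$ has rank $s$, then
$$0\le c_{p,r}(Z)\le M_p(r)\,p^{2rs-sn/2}.$$
Moreover, $c_{p,r}(0)\ge M_p(r)(1-p^{r-n})$.
\end{prop}
\begin{proof}
The left-hand side counts the $n\times r$ matrices $V$ with $AV=0$. It therefore equals $p^{-rn}\sum_{V,W}e(\tr(W^\top AV)/p)$, which gives the expansion with
$$c_{p,r}(Z)=p^{-rn}\,\#\{(V,W): VW^\top+WV^\top=Z\}.$$
Give $\mathbb H=\F_p^r\oplus\F_p^r$ the form $((v,w),(v',w'))\mapsto v\cdot w'+v'\cdot w$. We are counting the linear maps $\F_p^n\to\mathbb H$ which pull this form back to $Z$. There are none if $s>2r$. It is classical that $\mathbb H$ has exactly $M_p(r)$ maximal totally isotropic subspaces, each of dimension $r$ (see \cite{Tay}).

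Choose a basis of $\F_p^n$ whose last $n-s$ vectors span the radical of $Z$. There are at most $p^{2rs}$ choices for the images of the first $s$ vectors. Their orthogonal complement $E$ is nondegenerate of dimension $2r-s$. The other images lie in a maximal totally isotropic subspace of $E$, which has dimension at most $r-s/2$. Every such subspace is the intersection of $E$ with a maximal totally isotropic subspace of $\mathbb H$, so there are at most $M_p(r)$ of them. This proves the upper bound. For the lower bound, count the surjections onto maximal totally isotropic subspaces of $\mathbb H$.
\end{proof}

\section{Majorant and minorant polynomials}\label{polys}
Euler's identities
$$\sum_{k\ge0}\frac{z^k}{\prod_{i=1}^k(p^i-1)}=\prod_{i\ge1}(1+zp^{-i}),\qquad \prod_{i\ge1}(1+p^{-i})=\prod_{i\ge0}(1-p^{-2i-1})^{-1}$$
show that
\begin{equation}\label{limit-moments}
\sum_{k\ge0}\pi_p(k)\,p^{rk}=M_p(r).
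\end{equation}
Since $p\ge 3$, we have $\prod_{i\ge1}(1-p^{-i})\ge1/2$, and hence
\begin{equation}\label{sizes}
\pi_p(k)\le 2p^{-k(k+1)/2},\qquad M_p(r)\le 4p^{r(r-1)/2}.
\end{equation}
For $0\le k\le r$, we define
$$L_{k,r}(X):=\prod_{\substack{0\le j\le r\\ j\ne k}}\frac{X-p^j}{p^k-p^j}=\sum_{j=0}^r a_jX^j.$$

\begin{lem}\label{sandwich}
The polynomial $L_{k,r}$ has the following properties.
\begin{itemize}
\item[(a)] For all integers $K\ge0$, we have $L_{k,r}(p^K)\ge \mathbf 1_{K=k}$ if $r-k$ is even, and $L_{k,r}(p^K)\le \mathbf 1_{K=k}$ if $r-k$ is odd.
\item[(b)] $\left|\sum_j a_jM_p(j)-\pi_p(k)\right|\le 4p^{-r}$.
\item[(c)] $\sum_j|a_j|M_p(j)\le 2^{r+5}$.
\end{itemize}
\end{lem}
\begin{proof}
We have $L_{k,r}(p^K)=\mathbf 1_{K=k}$ for $K\le r$. For $K>r$, the sign of $L_{k,r}(p^K)$ is $(-1)^{r-k}$. This proves (a).

Since $|p^k-p^j|=p^{\max(j,k)}(1-p^{-|k-j|})$, the denominator of $L_{k,r}$ has absolute value at least $\frac14p^{r(r+1)/2}$. Thus, for $K=r+d$ with $d\ge1$,
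$$\pi_p(K)\,|L_{k,r}(p^K)|\le 8\,p^{rK-r(r+1)/2-K(K+1)/2}=8\,p^{-r-d(d+1)/2}.$$
Summing over $d$ and using (\ref{limit-moments}) gives (b).

The coefficient of $X^j$ in the numerator has absolute value at most $2^rp^{(j+1)+\dots+r}$. Hence $|a_j|\le 2^{r+2}p^{-j(j+1)/2}$, and (c) follows from (\ref{sizes}).
\end{proof}

\section{Sumsets of short vectors}\label{sumsets}
In Sections \ref{sumsets}--\ref{counting}, we fix an integer $s_0\ge300$, and all constants may depend on $\alpha$ and $s_0$. The value $s_0=300$ suffices for Theorems \ref{main} and \ref{main-laplace}. Choose $0<\gamma<1/s_0$ with $h(\gamma)\le(\log 2)/200$, and put
$$\beta=\frac{\alpha\gamma}{16},\qquad \delta=\frac1{3s_0}.$$
We call $u\in R^s$ \emph{short} if $\|u\|^2\le\beta s$. The next lemma is a discrete counterpart of the doubling inequality in \cite{HKSS}. Its proof uses compressions, as in \cite{BL} and \cite{GT}.

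\begin{lem}\label{doubling}
Let $X\subseteq R^s$ be a set of short vectors. Suppose that either
\begin{itemize}
\item[(i)] $s\le s_0$ and $|X|\ge2$, or
\item[(ii)] $m=p\ge2^{80}$ is prime and $|X|\ge p^{s/10}$.
\end{itemize}
Then $|X+X|\ge e^{\delta s}|X|$.
\end{lem}
\begin{proof}
Let $B=\{x\in R:\|x\|^2<\alpha/16\}$, and let $Y,Y'\subseteq B^d$ be nonempty. The stabiliser of $Y+Y'$ lies in $(Y+Y')-(Y+Y')$, so each coordinate $x$ of each of its elements has $\|x\|^2<\alpha$. By Lemma \ref{length}, the stabiliser is trivial. Kneser's theorem gives
\begin{equation}\label{kneser}
|Y+Y'|\ge|Y|+|Y'|-1.
\end{equation}
A short vector has at most $\gamma s$ coordinates outside $B$. If $s\le s_0$, then $X\subseteq B^s$, and so $|X+X|\ge\frac32|X|\ge e^{\delta s}|X|$. We may therefore assume (ii) and $s>s_0$.

We first claim that if $d\le s$, $Y\subseteq B^d$ and $|Y|\ge 2^{s+1}p^{s/40}$, then
\begin{equation}\label{box}
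|Y+Y|\ge 2^{s/40-1}|Y|.
\end{equation}
Replace the first factor $R$ by $\Z$, and replace each fibre of $Y$ in that direction, of size $t$ say, by $\{0,\dots,t-1\}$. This preserves $|Y|$. It does not increase $|Y+Y|$, by (\ref{kneser}) in dimension one applied to pairs of fibres. Do the same in the other directions, and then repeat inside $\Z^d$ until nothing changes. The process stops, because each further change lowers the sum of all coordinates. We obtain a set $D\subseteq\{0,\dots,p-1\}^d$ which is closed under lowering positive coordinates, with $|D|=|Y|$ and $|D+D|\le|Y+Y|$.

For $a\in D$ and $\epsilon\in\{0,1\}^d$ supported inside the support of $a$, the points $2a-\epsilon=a+(a-\epsilon)$ are distinct elements of $D+D$. At most $2^sp^{s/40}\le|D|/2$ points of $D$ have fewer than $s/40$ nonzero coordinates. This proves (\ref{box}).

By the pigeonhole principle, there is a subset $X'\subseteq X$ with $|X'|\ge2^{-s/200}|X|$ whose elements all have the same set $I$ of coordinates outside $B$. Here $|I|\le s/40$. Split $X'$ into classes according to the values of the coordinates in $I$. The classes of size at least $|X'|/(2p^{s/40})$ cover at least half of $X'$. Since $p^{s/20}\ge 2^{4s}$, each of them is large enough for (\ref{box}) to apply to its remaining coordinates. As $p$ is odd, different classes have disjoint sumsets. Hence
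$$|X+X|\ge 2^{s/40-2-s/200}|X|\ge 2^{s/100}|X|\ge e^{\delta s}|X|.\qedhere$$
\end{proof}

For a subgroup $U\subseteq R^s$, a homomorphism $f:U\to R^N$ and $\nu>0$, we define
$$\Psi_\nu(f):=\sum_{u\in U}e^{-\nu\|f(u)\|^2},\qquad \Psi^\circ_\nu(f):=\sum_{\substack{u\in U\\ u\text{ short}}}e^{-\nu\|f(u)\|^2}.$$

\begin{cor}\label{gain}
Suppose that $s\le s_0$, or that $m\ge2^{80}$ is prime and $U=R^s$. Then
$$\Psi^\circ_\nu(f)\le|U|^{1/10}+e^{-\delta s}\,\Psi_{\nu/4}(f).$$
\end{cor}
\begin{proof}
Let $X(t)$ be the set of short $u\in U$ with $\|f(u)\|^2\le t$. Every $u\in X(t)+X(t)$ has $\|f(u)\|^2\le4t$. By Lemma \ref{doubling},
$$|X(t)|\le|U|^{1/10}+e^{-\delta s}\,\#\{u\in U:\|f(u)\|^2\le4t\}.$$
Integrate against $\nu e^{-\nu t}\,dt$ over $t\ge0$.
\end{proof}

\section{Moments for independent entries}\label{iid}
The proof of the next proposition follows the proof of the main theorem of \cite{HKSS}, with Corollary \ref{gain} in place of their comparison inequality over $\Q$.

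\begin{prop}\label{corank}
Let $0<\mu\le1/2$, and let $H$ be an $N\times N$ matrix whose entries are independent copies of $\eta_\mu$. There is $a=a(\mu)>0$ such that, for all admissible primes $p$ and all $k\ge0$,
$$\P(K_p(H)=k)\le 20^N\left(p^{-ak^2}+e^{-akN}\right).$$
\end{prop}
\begin{proof}
We take $m=p$ and $1\le k\le N$. Let $X_1,\dots,X_N$ be the rows of $H$. Put $N'=\lceil N/2\rceil$, and let $Y_1,\dots,Y_{N'}$ be further independent vectors whose coordinates are independent copies of $\eta_{\mu/8}$. For a subspace $V\subseteq\F_p^N$ of codimension $k$, put
$$\rho(V)=\P(X_1\in V),\qquad \rho'(V)=\P(Y_1\in V).$$
If the rows span $V$, then some $N-k$ of them span $V$ and the other $k$ lie in $V$. Thus, for any $\rho_0>0$,
\begin{equation}\label{thin}
\P\big(\text{the rows span some $V$ of codimension $k$ with }\rho(V)\le\rho_0\big)\le2^N\rho_0^k.
\end{equation}
If $p<2^{80}$, the proposition follows from (\ref{odlyzko}) and (\ref{thin}). Suppose that $p\ge2^{80}$, and put
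$$\kappa=\mu\alpha/8,\qquad \rho_0=\max\left(2p^{-9k/10},\,e^{-\kappa N/2}\right).$$
It remains to treat the subspaces with $\rho(V)>\rho_0$.

Some $k$ coordinates identify $V^\perp$ with $U=\F_p^k$. The inverse map $f:U\to V^\perp$ satisfies $\|f(u)\|\ge\|u\|$. By Fourier inversion and (\ref{lazy}),
$$\rho(V)\le p^{-k}\Psi_\mu(f),\qquad \rho'(V)\ge p^{-k}\Psi_{\mu/4}(f).$$
The vectors which are not short contribute at most $e^{-3\mu\beta k/4}\Psi_{\mu/4}(f)$ to $\Psi_\mu(f)$. With $b=\min(\delta,3\mu\beta/4)$, Corollary \ref{gain} gives $\rho(V)\le p^{-9k/10}+2e^{-bk}\rho'(V)$. Since $\rho(V)>\rho_0$, we obtain
\begin{equation}\label{ratio}
\rho(V)\le4e^{-bk}\rho'(V).
\end{equation}

Suppose that the $X_i$ span $V$ and that all the $Y_j$ lie in $V$. Choose a basis $Y_J$ of the span of the $Y_j$, and extend it by rows $X_I$ to a basis of $V$, so that $|I|+|J|=N-k$. We now fix $I,J$ and condition on $X_I$ and $Y_J$. If $|J|<N'$, the span of $Y_J$ has codimension at least $N/2$. By (\ref{odlyzko}), each remaining $Y_j$ lies in this span with probability at most $e^{-\kappa N/2}\le\rho(V)$. Each remaining $X_i$ lies in $V$ with probability $\rho(V)$. There are $N'+k$ remaining vectors in all. Therefore
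$$\P(\text{the $X_i$ span }V)\,\rho'(V)^{N'}\le\rho(V)^{N'}\sum_{I,J}\P(X_I,Y_J\text{ span }V).$$
We apply (\ref{ratio}) and sum over $V$. As there are at most $4^N$ pairs $(I,J)$, these subspaces contribute at most $4^N(4e^{-bk})^{N'}\le16^Ne^{-bkN/2}$. Together with (\ref{thin}), this proves the proposition.
\end{proof}

We call a tuple $\mathbf s=(s_p)_{p\mid m}$ of nonnegative integers a \emph{type} if $s:=\sum_p s_p\ge1$ and either $m$ is prime or $s\le s_0$. We put $d:=\prod_p p^{s_p}$.

\begin{prop}\label{apriori}
For $0<\nu\le1$ and $\varepsilon>0$, there is $c=c(\nu,\varepsilon)>0$ with the following property. Let $\mathbf s$ be a type with $s\log m\le cN$, and let $U\subseteq R^s$ be a subgroup of order $d$. Then
$$\sum_{f\in\Hom(U,R^N)}\Psi_\nu(f)^N\le d^N e^{\varepsilon sN}.$$
\end{prop}
\begin{proof}
Let $H$ and $a$ be as in Proposition \ref{corank}, with $\mu=\nu/2$. We regard $f$ as a column vector with entries in $\Hom(U,R)\cong\prod_p\F_p^{s_p}$. By (\ref{lazy}) and the orthogonality of characters,
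$$\Psi_\nu(f)\le\sum_{u\in U}\prod_{i=1}^N\left(1-\mu\|f_i(u)\|^2\right)=d\;\P\Big(\sum_i H_{1i}f_i=0\Big).$$
Consequently,
$$\sum_f\Psi_\nu(f)^N\le d^N\,\E\,\#\{f:Hf=0\}=d^N\,\E\prod_p p^{s_pK_p(H)}.$$
For $0\le t\log p\le aN$, Proposition \ref{corank} gives
$$\E\,p^{tK_p(H)}\le20^N\sum_{k=0}^N\left(p^{tk-ak^2}+1\right)\le80^Np^{t^2/(4a)}.$$
At most $s_0$ of the $s_p$ are nonzero. If $q\ge s_0$ and $c\le a/q$, then H\"older's inequality gives
$$\E\prod_p p^{s_pK_p(H)}\le\prod_{p:\,s_p\ge1}\left(\E\,p^{qs_pK_p(H)}\right)^{1/q}\le\exp\left(\frac{5s_0N}{q}+\frac{qcsN}{4a}\right).$$
We choose $q$ large, and then $c$ small.
\end{proof}

\section{Strategy for proof of main theorem}\label{strategy}
For a symmetric $n\times n$ matrix $Z$ over $R$, let
$$\En(Z):=\sum_{i\ne j}\|Z_{ij}\|^2.$$
Let $\mathcal Z(\mathbf s)$ be the set of such matrices with rank $s_p$ modulo each $p\mid m$. The proof has three steps. The first is the following estimate, whose proof we postpone to the next section.

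\begin{prop}\label{count}
There is $0<c_0\le1$ such that, for every type $\mathbf s$ with $s\log m\le c_0n$,
$$\sum_{Z\in\mathcal Z(\mathbf s)}e^{-\En(Z)/64}\le 3\,d^{n/2}e^{-c_0sn}.$$
\end{prop}

The second step is to deduce the moments.

\begin{thm}\label{moments}
Let $A$ be given by $(\ref{wigner})$ or $(\ref{laplace})$, and put $c_1=c_0/4$. Let $(r_p)_{p\mid m}$ be nonnegative integers with sum $r$. Suppose that $m$ is prime or $2r\le s_0$, and that $r\log m\le c_1n$. Then
$$\E\prod_{p\mid m}p^{r_pK_p(A)}=\left(1+O(e^{-c_1n})\right)\prod_{p\mid m}M_p(r_p).$$
\end{thm}
\begin{proof}
We first show that there is a bijection $Z\mapsto Z'$ of the symmetric matrices over $R$, preserving the rank modulo each $p$, such that
\begin{equation}\label{decay}
|\E\, e(\langle A,Z\rangle/m)|\le e^{-\En(Z')/64}.
\end{equation}
For the model (\ref{wigner}), this follows from (\ref{char}) with $Z'=Z$. For the model (\ref{laplace}), put
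$$D_{ij}=\tfrac12(\be_i-\be_j)^\top Z(\be_i-\be_j)\qquad(0\le i,j\le n).$$
The left-hand side of (\ref{decay}) is at most $\exp(-\frac12\sum_{i<j}\|D_{ij}\|^2)$. Let $Z'$ be the matrix of the form $Z$ in the basis $\be_i-\be_{i-1}$, $1\le i\le n$. Then
$$Z'_{ij}=D_{i-1,j}+D_{i,j-1}-D_{ij}-D_{i-1,j-1}.$$
Hence $\En(Z')\le32\sum_{i<j}\|D_{ij}\|^2$, and (\ref{decay}) follows.

We now multiply the expansions of Proposition \ref{fourier} over $p\mid m$, and combine the frequencies $Z_p$ into $Z=\sum_p(m/p)Z_p$. We may omit the primes with $r_p=0$, so at most $s_0$ primes remain. Since $r\le n/4$, the term $Z=0$ is $(1+O(3^{-n/2}))\prod_pM_p(r_p)$. Every other $Z$ lies in $\mathcal Z(\mathbf s)$ for a type $\mathbf s$ with $s_p\le2r_p$. By (\ref{decay}) and Proposition \ref{count}, the contribution of this type, divided by $\prod_pM_p(r_p)$, has absolute value at most
$$m^{2rs}d^{-n/2}\cdot3\,d^{n/2}e^{-c_0sn}\le3e^{-c_0sn/2}.$$
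There are $O(1)$ types for each value of $s$, and we sum over $s\ge1$.
\end{proof}

The third step is to apply the polynomials of Section \ref{polys}.

\begin{proof}[Proof of Theorems \ref{main} and \ref{main-laplace}]
Take $s_0=300$ and $c_2=c_1/3$. For $p\le e^{c_2n}$, put $r=\lceil c_2n/\log p\rceil$. Then $(r+1)\log p\le c_1n$, so Theorem \ref{moments} applies to all moments of order at most $r+1$. For $k\le r$, one of $L_{k,r}$ and $L_{k,r+1}$ is a majorant and the other is a minorant. Lemma \ref{sandwich} gives
$$\big|\P(K_p(A)=k)-\pi_p(k)\big|\ll p^{-r}+2^re^{-c_1n}\ll e^{-c_2n}.$$
By (\ref{sizes}), we have $\sum_{k>r}\pi_p(k)\le p^{-r}$. Taking complements, we find that $\P(K_p(A)>r)\ll ne^{-c_2n}$. Thus the sum in Theorem \ref{main} is $O(ne^{-c_2n})$, and we may take $c=c_2/3$. Finally, (\ref{divis}) follows from $1-\pi_p(0)=p^{-1}+O(p^{-3})$.
\end{proof}

\section{Symmetric matrices of small rank}\label{counting}
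In this section, we prove Proposition \ref{count}. Let $m'$ be the product of the primes with $s_p\ge1$. The entries of $Z$ lie in $(m/m')R\cong\Z/m'\Z$, and this identification preserves $\|\cdot\|$. We may therefore assume that every $s_p\ge1$, so that $m\le d\le m^s$.

We choose constants in the following order.
\begin{enumerate}
\item[1.] We take $m_0\ge(12e^{2s_0})^5$ so large that $1-m_0^{-1/40}\ge e^{-\delta/2}$. In particular, $m_0\ge2^{80}$.
\item[2.] We take $\theta>0$ so small that $\zeta:=2\theta/\beta$ and $\zeta':=2\theta m_0^2/\alpha$ are at most $1/40$, and
$$h(\zeta)+\theta\le\delta/24,\qquad h(\zeta')+\zeta'\log m_0\le1/10.$$
\item[3.] We put $\varepsilon=\theta/512$.
\item[4.] We take $c_0\le\varepsilon/3$ so small that Proposition \ref{apriori} applies with this $\varepsilon$, with $\nu=1/128$ and with $N=\lfloor n/2\rfloor$.
\end{enumerate}
The hypothesis $s\log m\le c_0n$ implies that $n\ge1/c_0$ and $s\le n$.

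\subsection{Parametrisation}
Let $Z\in\mathcal Z(\mathbf s)$. Choose a set $I$ of $s$ rows which span the row space modulo every $p\mid m$. Put
$$x_j=(Z_{ij})_{i\in I}\in R^s\qquad(1\le j\le n),$$
and let $U$ be the subgroup generated by the $x_j$. The map $v\mapsto\sum_jv_jx_j$ has the same kernel as $Z$. Hence $|U|=d$, and there is a nondegenerate symmetric bilinear form $Q:U\times U\to R$ with
$$Z_{ij}=Q(x_i,x_j).$$
The data $(U,Q,x_1,\dots,x_n)$ determine $Z$. Since $U$ can be generated by $s$ elements, there are at most $m^{2s^2}\le e^{2c_0sn}$ pairs $(U,Q)$.

For $P\subseteq\{1,\dots,n\}$, define $f_P:U\to R^P$ by $f_P(u)=(Q(x_i,u))_{i\in P}$. Then
\begin{equation}\label{block}
\sum_{j\notin P}\|f_P(x_j)\|^2\le\En(Z).
\end{equation}
Let $S=\{1,\dots,N\}$ and $T=\{N+1,\dots,2N\}$. As $Q$ is nondegenerate, different tuples $x_S=(x_i)_{i\in S}$ give different maps $f_S$. By Proposition \ref{apriori},
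\begin{equation}\label{Sigma}
\Sigma:=d\sum_{(U,Q)}\ \sum_{x_S\in U^N}\Psi_{1/128}(f_S)^N\le m^{3s^2}d^Ne^{\varepsilon sN}\le d^{n/2}e^{2\varepsilon sn}.
\end{equation}
The initial factor $d$ allows for the choice of $x_n$ when $n$ is odd.

\subsection{Large values of $\En(Z)$}
If $\En(Z)>\theta sn$, then (\ref{block}) gives
$$e^{-\En(Z)/64}\le e^{-\theta sn/128}\prod_{j\in T}e^{-\|f_S(x_j)\|^2/128}.$$
Summing over $x_j$ for $j\in T$, we see that these matrices contribute at most
\begin{equation}\label{large}
e^{-\theta sn/128}\,\Sigma\le d^{n/2}e^{-\theta sn/256}.
\end{equation}

\subsection{Small values of $\En(Z)$}
We now count the matrices with $\En(Z)\le\theta sn$. The rows in $I$ contain $s$ diagonal entries, so
\begin{equation}\label{rows}
\sum_{j=1}^n\|x_j\|^2\le\En(Z)+s\le2\theta sn.
\end{equation}
In particular, the set $J$ of indices $j$ for which $x_j$ is not short has size at most $\zeta n$. There are three cases.

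\medskip
\noindent\textbf{Case 1:} $m<m_0$. By Lemma \ref{length} and (\ref{rows}), at most $\zeta'sn$ of the $sn$ coordinates of $x_1,\dots,x_n$ are nonzero. So there are at most $e^{sn/10}$ choices for these vectors. Since $d\ge3^s$, the number of matrices is at most
\begin{equation}\label{case1}
e^{2c_0sn+sn/10}\le d^{n/2}e^{-sn/4}.
\end{equation}

\medskip
\noindent\textbf{Case 2:} $m\ge m_0$ and $\Psi^\circ_{1/20}(f_S)\ge d^{1/8}$. If $m$ is prime, then $U=R^s$, and otherwise $s\le s_0$. Thus Corollary \ref{gain} applies. Since $d^{1/10}\le m_0^{-1/40}\,\Psi^\circ_{1/20}(f_S)$, it gives
$$\Psi^\circ_{1/20}(f_S)\le e^{\delta/2-\delta s}\,\Psi_{1/80}(f_S)\le e^{-\delta s/2}\,\Psi_{1/128}(f_S).$$
Fix $U$, $Q$, $x_S$ and $J$. By (\ref{block}), the number of choices for $(x_j)_{j\in T}$ is at most
$$e^{\theta sn}\,\Psi^\circ_{1/20}(f_S)^{|T\setminus J|}\,\Psi_{1/20}(f_S)^{|T\cap J|}\le e^{\theta sn-\delta sn/6}\,\Psi_{1/128}(f_S)^N,$$
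because $|T\setminus J|\ge n/3$. There are at most $e^{h(\zeta)n}$ choices for $J$. By (\ref{Sigma}), the number of matrices in this case is at most
\begin{equation}\label{case2}
e^{(h(\zeta)+\theta-\delta/6)sn}\,\Sigma\le d^{n/2}e^{-\delta sn/12}.
\end{equation}

\medskip
\noindent\textbf{Case 3:} $m\ge m_0$ and $\Psi^\circ_{1/20}(f_S)<d^{1/8}$. Let $P$ be a random subset of $S$ containing each index independently with probability $1/10$. For $0\le y\le1$, we have $\frac9{10}+\frac1{10}e^{-y}\le e^{-y/20}$. Hence
$$\E\,\Psi_1^\circ(f_P)\le\Psi^\circ_{1/20}(f_S)<d^{1/8},\qquad \E\,|P|\le n/20.$$
By Markov's inequality, there is a set $P$ with $|P|\le3n/20$ and $\Psi_1^\circ(f_P)\le3d^{1/8}$.

We first choose $(U,Q)$. There are then at most $4^n$ choices for $(P,J)$, and at most $d^{7n/40}$ choices for the $x_j$ with $j\in P\cup J$. These determine $f_P$. The remaining $x_j$ are short and satisfy (\ref{block}), so they can be chosen in at most $e^{\theta sn}(3d^{1/8})^n$ ways. The number of matrices in this case is therefore at most
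\begin{equation}\label{case3}
12^n\,d^{3n/10}\,e^{(\theta+2c_0)sn}\le d^{n/2}e^{-sn}.
\end{equation}
Here we used $d^{1/5}\ge12e^{2s}$. This holds because $d\ge m_0$ when $s\le s_0$, and $d\ge m_0^s$ when $m$ is prime.

\medskip
For a given $m$, the sum in Proposition \ref{count} is bounded either by (\ref{large}) and (\ref{case1}), or by (\ref{large}), (\ref{case2}) and (\ref{case3}). Each of these is at most $d^{n/2}e^{-c_0sn}$. This proves Proposition \ref{count}, and completes the proofs of Theorems \ref{main} and \ref{main-laplace}. \qed

\section{Applications}\label{apps}

\begin{proof}[Proof of Theorem \ref{irred}]
We follow the method of \cite{BV}, \cite{Eb} and \cite{FJSS}. Every odd prime is admissible with $\alpha=1/2$. Put $x=e^{cn}$, with $c$ as in Theorem \ref{main}. Under our hypothesis, the prime ideal theorem \cite{LO} states that, for a number field $F$,
$$\sum_{N\mathfrak p\le x}\log N\mathfrak p=x+O\left(x^{1/2}\log x\,\big(\log|D_F|+[F:\Q]\log x\big)\right),$$
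where $D_F$ is the discriminant and the implied constant is absolute.

Let $g$ be the product of the distinct irreducible factors of the characteristic polynomial of $A$. Let $t$ be their number, and let $\Delta$ be the discriminant of $g$. The roots of $g$ lie in $[-n,n]$, so $\log|\Delta|\le n^2\log(2n)$. For $j=1,2$, put
$$N_j(p)=\#\{\lambda\in\F_p: K_p(A-\lambda I)\ge j\},\qquad S_j=\sum_{2<p\le x}N_j(p)\log p.$$
If $p\nmid\Delta$, then $N_1(p)$ is the total number of prime ideals of norm $p$ in the $t$ fields defined by the factors of $g$. The discriminants of these fields have product dividing $\Delta$. It follows that
$$S_1=tx+O(n^4x^{1/2}).$$
On the other hand, Theorem \ref{main}, applied to each $A-\lambda I$, gives
$$\E\, N_1(p)=1+O(p^{-2}+x^{-1}),\qquad \E\, N_2(p)\ll p^{-2}+x^{-1}.$$
Hence $\E\, t=1+O(n^4x^{-1/2})$, and so $\P(t\ge2)\ll n^4x^{-1/2}$.

Suppose that $t=1$ and that the characteristic polynomial is a proper power of $g$. Since $A$ is real and symmetric, $g(A)=0$. For $p\nmid\Delta$, the matrix $A$ is therefore diagonalisable over $\overline{\F}_p$, and $N_2(p)=N_1(p)$. So $S_2\ge x/2$ when $n$ is large. Since $\E\, S_2\ll1$, this event has probability $O(1/x)$.
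\end{proof}

\begin{proof}[Proof of Theorem \ref{clt}]
As $\xi$ is non-constant, there is $\alpha>0$ for which all but finitely many primes are admissible. Let $c$ be as in Theorems \ref{main} and \ref{main-laplace}, and put
$$y=\exp\left((\log\log n)^2\right),\qquad z=\exp(n/\log n),\qquad I_p=\mathbf 1_{p\mid\det A},\qquad W=\sum_{y<p\le z}I_p.$$
By (\ref{divis}) and Mertens' theorem, $\E\,|\omega(\det A,e^{cn})-W|\ll\log\log n$. Moreover,
$$\sigma^2:=\sum_{y<p\le z}\frac1p=\log n+O(\log\log n).$$
It suffices to show that $(W-\sigma^2)/\sigma$ tends to a standard Gaussian variable.

With $X=p^{K_p(A)}$, put
$$u_p=1-L_{0,1}(X)=\frac{X-1}{p-1},\qquad v_p=L_{0,2}(X)-L_{0,1}(X)=\frac{(X-1)(X-p)}{(p-1)(p^2-1)}.$$
By Lemma \ref{sandwich}(a), we have $0\le u_p-I_p\le v_p$. Fix $\ell\ge1$, and let $m$ be a product of at most $\ell$ distinct primes in $(y,z]$. Then
$$0\le\prod_{p\mid m}u_p-\prod_{p\mid m}I_p\le\sum_{p\mid m}v_p\prod_{q\mid m,\ q\ne p}u_q.$$
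We expand the products of the $u_p$ and $v_p$, and apply Theorem \ref{moments} with $s_0=\max(300,4\ell)$. This is permissible for large $n$, since $\log m\le\ell n/\log n$. We have $M_p(0)=1$, $M_p(1)=2$ and $M_p(2)=2(p+1)$. On replacing $X^j$ by $M_p(j)$, the polynomial $u_p$ becomes $1/(p-1)$. If we also take absolute values of the coefficients, then $u_p$ becomes $O(p^{-1})$ and $v_p$ becomes $O(p^{-2})$. Hence
\begin{equation}\label{joint}
\E\prod_{p\mid m}I_p=\frac1m\left(1+O_\ell(1/y)\right).
\end{equation}

We conclude as in Billingsley's proof of the Erd\H{o}s--Kac theorem \cite{Bil}. Let $W'$ be a sum of independent Bernoulli variables with means $1/p$, $y<p\le z$. By (\ref{joint}), we have $\E\, W^j-\E\, (W')^j\ll_\ell\sigma^{2j}/y$ for $j\le\ell$. Therefore
$$\E\,(W-\sigma^2)^\ell-\E\,(W'-\sigma^2)^\ell\ll_\ell\frac{(\log n)^\ell}{y}\longrightarrow0.$$
The variance of $W'$ is $\sigma^2+O(1)$ and each of its cumulants is $O(\sigma^2)$. So the moments of $(W'-\sigma^2)/\sigma$ tend to the Gaussian moments, and the same holds for $(W-\sigma^2)/\sigma$. The theorem follows by the method of moments.
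\end{proof}

\end{document}
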